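# The monotonicity of mean passage times in first passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study first passage percolation on $\mathbf Z^d$, $d\ge2$, with i.i.d. weights that have a finite mean and a subcritical mass at zero. Hammersley and Welsh conjectured in 1965 that the mean passage time along an axis increases with the distance. We prove this for all large distances, in the sharp form
$$Ea_{0,n+1}-Ea_{0n}\to\mu,$$
where $\mu>0$ is the time constant. The same limit holds for cylinder and point-to-plane times. In the plane there is no further hypothesis. For $d\ge3$ we exclude only the laws with a positive minimum whose mass is at least the oriented percolation threshold. Nothing is assumed about the limit shape.

The main estimate is that the number of places where a nearly optimal path can cross a typical hyperplane grows subexponentially in the allowed loss of time.

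## 1 Introduction of the model and results

Give the edges of $\mathbf Z^d$, $d\ge2$, independent nonnegative weights $t(e)$ with a common law. The time $T(\pi)$ of a path $\pi$ is the sum of its weights, and $T(x,y)$ is the infimum of $T(\pi)$ over paths from $x$ to $y$. The *level* of a vertex $x$ is its first coordinate $x_1$. Hammersley and Welsh (1965) introduced
$$a_{0n}=T(\mathbf 0,ne_1),\qquad b_{0n}=\inf\{T(\mathbf 0,x):x_1=n\},$$
together with the corresponding cylinder times $t_{0n}$ and $s_{0n}$. For the cylinder times, every vertex of the path except its two ends must have level strictly between $0$ and $n$. We assume
$$Et(e)<\infty,\qquad P(t(e)=0)<p_c(d),\tag{1.1}$$
where $p_c(d)$ is the bond percolation threshold. Then $\mu(x)=\lim ET(\mathbf 0,\lfloor nx\rfloor)/n$ is a norm. Each of the four times, divided by $n$, converges in $L^1$ to $\mu:=\mu(e_1)>0$. See Kesten (1986) or Auffinger, Damron and Hanson (2017).

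Hammersley and Welsh conjectured that $Et_{0n}$ is nondecreasing in $n$. Van den Berg (1983) gave a counterexample with zero-one weights that are rarely one, a case outside (1.1). The question that remained is whether $Et_{0n}$ and $Ea_{0n}$ increase for all large $n$. Subadditivity gives only the Cesàro limit of the increments. Even the bound $Ea_{0n}=n\mu+O(\sqrt n\log n)$ of Alexander (1997), which needs stronger moments, does not control a single increment.

Several special cases are known. Alm and Wierman (1999) obtained monotonicity for certain planar times with cylinder or half-space restrictions. The half-plane increments are identified in Ahlberg, Deijfen and Hoffman (2018). Howard (2001) treated a rotationally invariant continuum model, and Ahlberg (2015a) treated essentially one-dimensional graphs. On $\mathbf Z^d$, Gouéré (2014) proved that $Ea_{0n}$ is monotone when the weights lie in an interval $[c,2c]$.

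For $d=2$ and continuous weights, convergence of the increments follows from the Busemann limits of Damron and Hanson (2017) if the limit shape is differentiable. Differentiability has recently been established for planar Gamma weights (OpenAI (2026)). That approach depends on planarity.

Let $t_*$ be the minimum of the support of $t(e)$, and let $\vec p_c(d)$ be the oriented bond percolation threshold. Our only other hypothesis is
$$d=2,\quad\text{or}\quad t_*=0,\quad\text{or}\quad P(t(e)=t_*)<\vec p_c(d).\tag{1.2}$$

**Theorem 1.** Assume (1.1) and (1.2), and let $\tau_n$ be any one of $a_{0n}$, $t_{0n}$, $b_{0n}$, $s_{0n}$. Then
$$\lim_{n\to\infty}(E\tau_{n+1}-E\tau_n)=\mu.$$
In particular, $Ea_{0n}$ and $Et_{0n}$ are strictly increasing for all large $n$.

**Remark 1.** In every dimension, the theorem covers all continuous laws with a finite mean and all subcritical zero-one laws.

**Remark 2.** The proof gives no rate of convergence. It does not decide monotonicity for small $n$, or when $\mu=0$.

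The starting point is an idea of Zhang (2006). If many vertices are nearly optimal, one tries independently to attach a fast path to each. Some of the trials succeed, and this contradicts an a priori bound on the sensitivity of the passage time. Zhang's fast paths consist of zero edges, and they save time $s$ with probability $e^{-Cs}$. In Section 3 we construct paths that save time $s$ with probability $e^{-\theta s}$, for arbitrarily small $\theta$. His argument then bounds the number of crossing points within $s$ of optimal by $e^{o(s)}$.

To apply this bound, we delete $k$ random layers of the lattice. The crossing points of the new optimal path are within $O(k)$ of optimal in the old lattice. They therefore carry only $o(k)$ information about which layers were deleted. Section 4 shows that these points essentially determine the path between them. It follows in Section 5 that inserting a layer costs on average what deleting one saves, and both amounts must equal $\mu$.

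Some other ideas are borrowed. Comparing consecutive distances by removing a layer appears in Gouéré (2014). Counting the places where a pattern can be inserted goes back to Kesten (1963). Planting a fast path inside a slow region is the method of van den Berg and Kesten (1993). The use of very rare favorable regions in Lemma 1 was suggested by the work of Junk and Lacoin (2024) on polymers.

## 2 Geometric properties of routes

Constant weights are trivial, and we exclude them. Fix one of the four times $\tau_n$ and write $g(n)=E\tau_n$. A path is *admissible* if it is allowed in the definition of $\tau_n$. Paths may repeat vertices unless we call them self-avoiding. We write $|\cdot|$ for the $\ell^1$ norm and $\pi[x,y]$ for a subpath. The letters $c,C$ denote positive constants that may change from line to line.

By symmetry and convexity, $\mu(x)\ge\mu x_1$. Define the compact set
$$W=\{w\in\mathbf R^{d-1}:\mu((1,w))=\mu\}.$$
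We use three known facts.

First, call a self-avoiding path with $j$ edges and displacement $z$ *$\epsilon$-fast* if its time is less than $\max\{c_0j,\ \mu(z)-\epsilon j\}$. There is $c_0>0$ such that, for every $\epsilon>0$,
$$P(\text{an $\epsilon$-fast path with $j$ edges starts at }\mathbf 0)\le C_\epsilon e^{-c_\epsilon j}.\tag{2.1}$$
This combines Proposition 5.8 of Kesten (1986) with the lower-tail bound $P(T(\mathbf 0,z)<\mu(z)-\epsilon j)\le C_\epsilon e^{-c_\epsilon j}$ for $|z|\le j$. The latter is Theorem 5.2 of Kesten (1986) on the axis; see Ahlberg (2015b) for general $z$.

Second, suppose vertices are marked independently with probability $q$. By Martin (2002),
$$E\max_A\#\{\text{marked vertices of }A\}\le CNq^{1/d},\tag{2.2}$$
where $A$ ranges over connected sets of $N$ vertices containing $\mathbf 0$.

Third,
$$\mu>t_*(1+|w|)\quad\text{for all }w\in W.\tag{2.3}$$
This is clear if $t_*=0$. If $t_*>0$ and $P(t(e)=t_*)<\vec p_c(d)$, Lemma 5.5 of van den Berg and Kesten (1993) gives $\mu(x)\ge(t_*+c)|x|$. In the remaining planar case, the boundary points of the limit shape with $\mu(x)=t_*|x|$ form the flat edges found by Marchand (2002). The boundary is differentiable at all these points, including the endpoints (Auffinger and Damron (2013), Theorem 2.1). The only supporting line there is diagonal, whereas a vertical line supports the shape in the directions given by $W$. This proves (2.3), which is our only use of (1.2).

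Call a vertex *$(\epsilon,r)$-bad* if an $\epsilon$-fast path with at least $r$ edges starts there. For fixed $j$, the translates of the event in (2.1) by $(2j+1)\mathbf Z^d$ are independent. Apply (2.2) to each residue class and sum over $j\ge r$. This gives
$$E\max_\pi\#\{(\epsilon,r)\text{-bad vertices of }\pi\}\le C_\epsilon Ne^{-c_\epsilon r},\tag{2.4}$$
where $\pi$ ranges over self-avoiding paths from $\mathbf 0$ with at most $N$ edges.

By (2.1), $\tau_n$ is attained. The *route* $\gamma$ is the first minimizer in a fixed enumeration of the finite self-avoiding paths.

*Layer* $j$ consists of the edges inside level $j$ and the edges between levels $j$ and $j+1$. A configuration $\omega$ is thus an i.i.d. sequence of layers. If $x_1<y_1$, let $T^\circ(x,y)$ be the passage time using only the layers $x_1,\dots,y_1-1$. Uniformly for $|z|\le CL$,
$$T^\circ(\mathbf 0,(L,z))\le\mu((L,z))+o(L)\quad\text{in probability}.\tag{2.5}$$
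To see this, choose a lattice vector $x$ of nearly the required direction, such that the mean passage time to $x$ inside some finite box is at most $\mu(x)+\epsilon|x|$. Concatenate translates of these box paths, and use deterministic paths near the two ends. The summands are integrable and finitely dependent, so the weak law applies. Compactness gives the uniformity.

For a path $\pi$ that visits level $j$, let $D_j(\pi)$ be the number of steps between its first and last visits. Let $V_j(\pi)$ be the passage time, inside level $j$, between the vertices of these two visits.

**Proposition 1.** There is $C_0$ with the following property. For each $\epsilon>0$ there are $\epsilon_0>0$ and $r<\infty$ such that, for large $n$, the following event has probability at least $1-\epsilon$. Every self-avoiding path $\pi$ from $\mathbf 0$ to level $n$ with $T(\pi)\le(\mu+\epsilon_0)n$ has at most $C_0n$ edges, and at most $\epsilon n$ of its vertices lie on levels $j$ with $D_j(\pi)+V_j(\pi)>r$.

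**Proof.** Take $\epsilon_0\le1$. The bound on the number of edges follows from (2.1).

Cut $\pi$ into pieces of $\ell$ edges and one shorter remainder. Call a piece *slow* if it gains fewer than $\kappa\ell$ levels, where $\kappa=\min\{1,c_0/(2\mu)\}$. For each piece consider its time minus $\mu$ times its gain in level. This quantity is always at least $-\mu\ell$. If the initial vertex is not $(\epsilon_0,\ell)$-bad, it is at least $-\epsilon_0\ell$, and it is at least $c_0\ell/2$ when the piece is also slow. The sum of these quantities is at most $\epsilon_0n$. Hence, by (2.4) with $\ell$ large, outside an event of probability $\epsilon/3$ the slow pieces contain at most $C\epsilon_0n$ edges.

Suppose a subpath with $k\ge\ell^2$ edges starts and ends on the same level. If $s$ of its edges lie in slow pieces contained in it, then
$$0\ge\kappa(k-2\ell-s)-s-2\ell.$$
So $s\ge\kappa k/4$ for large $\ell$. Any finite family of intervals has a subfamily with the same union that covers no point more than twice. Therefore all such subpaths together contain at most $C\epsilon_0n$ vertices. Choose $\epsilon_0$ to make this at most $\epsilon n/2$.

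If $D_j(\pi)<\ell^2$ and $V_j(\pi)>K\ell^2$, then every vertex of $\pi$ on level $j$ is within distance $2\ell^2$ of an edge of weight greater than $K$. Apply (2.2) to residue classes again. For large $K$, outside an event of probability $\epsilon/3$, there are at most $\epsilon n/2$ such vertices. Take $r=(K+1)\ell^2$. $\Box$

We use two operations on configurations, and we *transport* paths along with them.

*Insertion at $j$* moves the layers numbered $j$ and higher up by one, and puts an independent new layer in position $j$. Each step of a path between levels $j-1$ and $j$ now needs one new edge. Let $Y_j^+$ be the total weight of the new edges needed by $\gamma$.

*Deletion at $j$* removes layer $j$ and moves the higher layers down by one. Steps between levels $j$ and $j+1$ disappear. An edge $e$ inside level $j$ receives the weight $t(e+e_1)$. So the time of $\gamma$ increases by at most
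$$Y_j^-=\sum_{e\in\gamma,\ e\text{ inside level }j}t(e+e_1).$$

From now on, $h$ is uniform on the integers in $[\sqrt n,n-\sqrt n]$ and independent of the weights. The limit $n\to\infty$ is always taken first. Thus "$X=o(L)$ in probability" means that $\lim_L\limsup_nP(|X|>\epsilon L)=0$ for every $\epsilon>0$. Shifting $h$ by an independent amount that is bounded in $n$ changes its law by $o(1)$ in total variation. Our probability estimates therefore apply to such shifted levels too. Let $y_j$ be the first vertex of $\gamma$ on level $j$.

**Proposition 2.** We have
$$\lim_{K\to\infty}\limsup_nE[Y_h^\pm;\,Y_h^\pm>K]=0.\tag{2.6}$$
The variables $D_h(\gamma)$ and $V_h(\gamma)$ are tight, and in probability
$$T(\gamma[y_h,y_{h+L}])=\mu L+o(L),\qquad \mu(y_{h+L}-y_h)=\mu L+o(L).\tag{2.7}$$

**Proof.** Let $|\gamma|$ be the number of edges of $\gamma$. By (2.1), $|\gamma|$ is at most $\tau_n/c_0$ plus a variable with an exponential tail. So $|\gamma|/n$ is uniformly integrable. Proposition 1 now gives the tightness. It also shows that the number $\nu_h$ of vertices of $\gamma$ on level $h$ is uniformly integrable. Since $Y_h^+$ is a sum of at most $\nu_h$ fresh weights, (2.6) holds for $Y_h^+$.

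If the weight of one edge $f$ is lowered, the new route either uses $f$ or equals the old route. Hence the event that $\gamma$ comes within distance one of $f$ is decreasing in $t(f)$. It is therefore negatively correlated with $t(f)1_{\{t(f)>K\}}$. Summing over $f$ gives
$$E(Y_h^--K\nu_h)_+\le C\,E[t(e);\,t(e)>K].$$
This proves (2.6) for $Y_h^-$.

Each edge of $\gamma$ lies in at most $L$ of the subpaths $\gamma[y_j,y_{j+L}]$. So $\gamma[y_h,y_{h+L}]$ has mean length at most $CL$ and mean time at most $(\mu+o(1))L$. By (2.4), for each $\epsilon$ the probability that $y_h$ is $(\epsilon,L)$-bad tends to zero with $L$. Consequently, in probability,
$$T(\gamma[y_h,y_{h+L}])\ge\mu(y_{h+L}-y_h)-o(L)\ge\mu L-o(L).$$
Together with the bound on the mean, this gives (2.7). $\Box$

**Proposition 3.** Let $\tilde\tau_n$ be the passage time after the layers $h,\dots,h+L-1$ are resampled independently. Then $\tilde\tau_n-\tau_n=o(L)$ in probability.

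**Proof.** Follow $\gamma$ to $y_h$, and cross the new layers to $y_{h+L}$. Move inside level $h+L$ to the last vertex of $\gamma$ on that level, and follow $\gamma$ to its end. By (2.5) and Proposition 2, this path has time at most $\tau_n+o(L)$. The opposite bound follows because $(\tau_n,\tilde\tau_n)$ is exchangeable. $\Box$

## 3 The subexponential number of nearly optimal crossings

Put $q(x,b)=P(T^\circ(\mathbf 0,x)\le b)$. Different layers are independent, so
$$q(x+x',b+b')\ge q(x,b)\,q(x',b').$$
Also $q(x,b)\ge c_\epsilon^{|x|}$ when $b\ge(t_*+\epsilon)|x|$. By the usual subadditivity argument, there is a finite convex function $J$ on the open set $\{(w,b):b>t_*(1+|w|)\}$ such that, locally uniformly,
$$-L^{-1}\log q\big((L,\lfloor Lw\rfloor),bL\big)\to J(w,b).\tag{3.1}$$
For $w\in W$, (2.3) places $(w,\mu)$ in this open set. By (2.5) and continuity, $J(w,\mu)=0$. Hence $J(w,\mu-\delta)/\delta$ decreases as $\delta\downarrow0$.

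**Lemma 1.** As $\delta\downarrow0$, $J(w,\mu-\delta)/\delta\to0$ uniformly on $W$.

**Proof.** By Dini's theorem, it suffices to treat one $w\in W$. Suppose the limit is $\theta_0>0$. Fix $\delta$ so small that
$$\Big(1-\frac1{2d+2}\Big)J(w,\mu-\delta)<\theta_0\delta.\tag{3.2}$$
For large $L$ put $x=(L,\lfloor Lw\rfloor)$. Call a vertex $y$ *hot* if $T^\circ(y,y+x)\le(\mu-\delta)L$, and let $p$ be the probability of this event. Set $R=p^{-1/(d+1)}$, which is exponentially large in $L$. For large $n$ define
$$k=\lfloor n/R\rfloor,\qquad n'=n+kL,\qquad x'=(n',\lfloor n'w\rfloor),\qquad v=x'-kx.$$
Then $v$ has level $n$, and $v=n(1,w)+O(k)$. The constants below depend on neither $L$ nor $n$.

Take $r$ from Proposition 1 with $\epsilon=1/4$. Let $A$ be the event that both of the following hold.

(a) The minimizing path $\pi$ for $T^\circ(\mathbf 0,v)$ has time at most $\mu n+Ck$ and at most $C_0n$ edges. There is a set $H$ of at least $n/C$ levels in $(0,n)$, more than $r$ apart, on which $D_j(\pi)+V_j(\pi)\le r$.

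(b) There is no sequence of $\lceil k/4\rceil$ hot vertices whose levels increase by at least $L$ at each step and whose polygonal length, starting from $\mathbf 0$, is at most $(C_0+1)n$.

We select $\pi$ and $H$ by fixed rules. There are at most $(CR)^{d\lceil k/4\rceil}$ candidate sequences in (b), and each is hot with probability $p^{\lceil k/4\rceil}$. Since $p=R^{-d-1}$, the probability of (b) tends to one. With (2.5) and Proposition 1, we get $P(A)\ge1/2$ for large $L$ and then large $n$.

Let $U$ be a set of $k$ levels in $(0,n)$. At each level of $U$, insert $L$ new layers and translate everything above them by $x$. For fixed $U$, this is a measure-preserving bijection from pairs (old configuration, new layers) to configurations.

Let $B_U$ be the image of the following event: $A$ occurs, $U\subset H$, and the $k$ vertices at which the translated $\pi$ first reaches the inserted blocks are hot. Then $P(B_U)=p^kP(A,\,U\subset H)$, so
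$$\sum_UP(B_U)\ge\tfrac12(pR/C)^k.\tag{3.3}$$
On $B_U$, follow $\pi$ and cross each inserted block by its hot path. After each block, move inside the level to the last visit of $\pi$ and continue. This shows that
$$T^\circ(\mathbf 0,x')\le\mu n'-k(\delta L-C)\quad\text{on }B_U.\tag{3.4}$$

Fix a configuration in $B_U$. We count the sets $U'$ for which it also belongs to $B_{U'}$. Such a set is determined by the levels of its $k$ hot vertices.

Consider those hot vertices whose $L$ layers avoid the blocks inserted for $U$. When these blocks are removed, the vertices become hot vertices of the old configuration, with polygonal length at most $C_0n+2k|x|\le(C_0+1)n$. By (b), there are fewer than $k/4$ of them. The remaining hot vertices have their levels in a fixed set of size at most $2kL$. So the number of sets $U'$ is at most
$$\sum_{i<k/4}\binom{n'}{i}\binom{2kL}{k-i}\le(CLR^{1/4})^k.$$

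Divide (3.3) by this bound and use (3.4). For large $L$,
$$q\big(x',\mu n'-k(\delta L-C)\big)\ge(pR^{1/2})^k.$$
Let $n\to\infty$. Since $J(w,\mu-\delta')\ge\theta_0\delta'$ for $0<\delta'<\delta$, we obtain
$$\theta_0(\delta L-C)\le\Big(1-\frac1{2d+2}\Big)\log\frac1p.$$
Dividing by $L$ and letting $L\to\infty$ contradicts (3.2). $\Box$

We can now run Zhang's argument. Let $y$ be on level $h$ and $y'$ on level $h+L$. Let $O(y,y')$ be the least total time of an initial part from $\mathbf 0$ to $y$ and a final part from $y'$ of an admissible path. The initial part must use only layers below $h$, and the final part only layers numbered $h+L$ and higher. Given $\delta,\eta>0$, let $N_h$ be the set of $y$ for which there is $y'=y+(L,z)$ with
$$\operatorname{dist}(z/L,W)\le\eta,\qquad O(y,y')\le\tau_n-\mu L+\delta L/2.\tag{3.5}$$

**Proposition 4.** For every $\theta>0$ there are $\delta,\eta>0$ such that
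$$\lim_{L\to\infty}\limsup_nP\big(\#N_h>e^{\theta\delta L}\big)=0.$$

**Proof.** By Lemma 1 and continuity, choose $\delta$ and $\eta$ so that $J(w,\mu-\delta)\le\theta\delta/3$ whenever $\operatorname{dist}(w,W)\le\eta$. Use (3.1), and discard long paths by (2.1). We find $C$ such that, for large $L$, each pair $y,y'$ in such a direction has the following property with probability at least $e^{-\theta\delta L/2}$. The pair is joined in the intervening layers by a path with at most $CL$ edges and time at most $(\mu-\delta)L$.

If $\#N_h>e^{\theta\delta L}$, select $cL^{-d}e^{\theta\delta L}$ points of $N_h$ that are more than $2CL$ apart, with a partner $y'$ for each. Resample the layers $h,\dots,h+L-1$. Given the old configuration, the trials for these pairs are independent, since they use disjoint edges. The probability that one succeeds tends to one. A success gives $\tilde\tau_n\le\tau_n-\delta L/2$, and by Proposition 3 this event has vanishing probability. $\Box$

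## 4 The rarity of long bypasses

An interval $I$ of levels is *$(S,M)$-bypassed* if there is an admissible path $\sigma$ with the following three properties.

- It is obtained from $\gamma$ by replacing one subpath with another, both of which stay within $M$ levels of $I$.
- Its time is at most $\tau_n+S$.
- It has no vertex in common with $\gamma$ on the levels in $I$.

We first construct a pattern that cannot be bypassed.

**Lemma 2.** Fix $S<\infty$ and $\epsilon>0$. For every large $L$ there are constants $\lambda,K$ such that the following holds for large $n$. One can replace the layers $h,\dots,h+L-1$ of $\omega$ by layers whose conditional law, given $(\omega,h)$, has density at most $K$ with respect to the i.i.d. law. With probability at least $1-\epsilon$, the new configuration $\hat\omega$ has these two properties.

(a) Some admissible path $\hat\gamma$ of time at most $\tau_n(\hat\omega)+\lambda-S$ agrees with $\gamma$ up to the first visit of $\gamma$ to level $h$ and from its last visit to level $h+L$. In between, $\hgamma$ stays in the levels $[h,h+L]$.

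(b) Any two admissible paths of time at most $\tau_n(\hat\omega)+\lambda$ share a vertex with level in $[h,h+L]$.

**Proof.** We choose a small $\kappa>0$, then a much smaller $\eta>0$, and then a large $L$. Constants may depend on $\kappa$ but not on $\eta$ or $L$. Fix $t^*>t_*$ with $P(t(e)\ge t^*)>0$.

First resample the layers independently, and write $\tilde T$ for the resulting times. If $\mu(y_{h+L}-y_h)>(\mu+\eta)L$, do nothing more. By (2.7), this case has vanishing probability.

Otherwise, let $x$ and $x'$ be lattice points nearest to the points at fractions $1/2$ and $1/2+\kappa$ of the segment from $y_h$ to $y_{h+L}$. Put $\ell=x_1'-x_1$. Join $x$ to $x'$ by a path $\Gamma$ with $|x'-x|$ edges that uses only the layers $x_1,\dots,x_1'-1$ and stays within bounded distance of the segment. By (2.3) and compactness,
$$G:=\mu(x'-x)-t_*|x'-x|\ge cL.$$

Condition the weights on $\Gamma$ to be at most $t_*+\eta$. Condition the other weights in these $\ell$ layers, within distance $L/4$ of $x$, to be at least $t^*$. Couple the result with the resampled configuration so that no weight off $\Gamma$ decreases. This defines $\hat\omega$, with times $\hat T$. Only $O(L^d)$ edges are conditioned, so the density bound holds.

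The following four statements hold with probability tending to one.

1. $\tilde\tau_n\ge\tau_n-\eta L$. This is Proposition 3.

2. A path $\hat\gamma$ of the form in (a) has $\hat T(\hat\gamma)\le\tau_n-G+C\eta L$. Build it as in Proposition 3, crossing from $y_h$ to $x$, then along $\Gamma$, and then to $y_{h+L}$. Apply (2.5) and Proposition 2.

3. Any $z,z'\in\Gamma$ are joined in the resampled layers by a path of $\tilde T$-time at most $\mu(z-z')+C\eta L$. Apply (2.5) to a finite net in $\Gamma$ of spacing $\eta L$, and the weak law to the portions of $\Gamma$ between net points.

4. Every path from $\Gamma$ to distance $L/4$ from $x$ has $\tilde T$-time at least $t_*|x'-x|+\kappa L$. This follows from (2.1) when $\kappa$ is small.

Assume these statements, and let $\pi$ be admissible. If $\pi$ avoids $\Gamma$, then $\hat T(\pi)\ge\tau_n-\eta L$. Otherwise, let $z$ and $z'$ be its first and last vertices on $\Gamma$. Since $\Gamma$ is straight up to a bounded error,
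$$\mu(z-z')-t_*|z-z'|=G\,|z_1-z_1'|/\ell+O(1).$$
Replace $\pi[z,z']$ by the path in statement 3, and apply statement 1. This yields
$$\hat T(\pi)\ge\tau_n-G-C\eta L+G\Big(1-\frac{|z_1-z_1'|}{\ell}\Big)+\Big(\hat T(\pi[z,z'])-t_*|z-z'|\Big).\tag{4.1}$$
The last two terms are nonnegative. Hence $|\tau_n(\hat\omega)-(\tau_n-G)|\le C\eta L$, and (a) holds with $\lambda=C'\eta L$ for a suitable $C'$.

Now suppose $\hat T(\pi)\le\tau_n(\hat\omega)+\lambda$. Then $\pi$ meets $\Gamma$, and each of the last two terms in (4.1) is at most $C\eta L$. For small $\eta$, it follows that $|z_1-z_1'|\ge0.9\ell$. By statement 4, applied to the excursions of $\pi[z,z']$ from $\Gamma$, this subpath stays within distance $L/4$ of $x$.

Each time it crosses one of the $\ell$ layers off $\Gamma$, the last term of (4.1) gains at least $t^*-t_*$. So there are at most $0.1\ell$ such crossings. Thus $\pi$ uses at least $0.8\ell$ of the $\ell$ edges of $\Gamma$ parallel to $e_1$. Any two such paths share an edge, which proves (b). $\Box$

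**Proposition 5.** Every sequence $n\to\infty$ has a subsequence along which, for every integer $S$,
$$\lim_{L\to\infty}\ \sup_M\ \lim_nP\big([h,h+L]\text{ is $(S,M)$-bypassed}\big)=0.$$

**Proof.** By diagonalization, choose a subsequence on which all the inner limits exist. Fix $S$, and denote these limits by $b(L,M)$. They increase with $M$; put $b(L)=\sup_Mb(L,M)$. A subinterval of a bypassed interval is bypassed, with a larger $M$. So $b(L)$ decreases to a limit $\beta$. Suppose $\beta>0$.

Fix $L,\lambda,K$ from Lemma 2 with $\epsilon=\beta/8$. Given $\xi>0$, choose $M$ with $b(L)-b(L,M)<\xi$. Then take a large $R$, and choose $M'\ge M$ with $b(R+L,M')>\beta/2$.

Let $Q$ be the set of $j\in[h,h+R)$ for which $[j,j+L]$ is not $(S,M)$-bypassed. Let $A_0$ be the event that $[h,h+R+L]$ is $(S,M')$-bypassed. On $A_0$, every such interval $[j,j+L]$ is $(S,M'+R)$-bypassed. Hence $E[\#Q;A_0]\le\xi R$ for large $n$, and
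$$A=A_0\cap\{\#Q\le4\xi R/\beta\}$$
has probability at least $\beta/4$.

Choose $j$ uniformly in $[h,h+R)$, and apply Lemma 2 at $j$. Call the outcome a *success* if $A$ occurs and properties (a) and (b) hold. A success has probability at least $\beta/8$.

Given $(\hat\omega,h)$, call $j$ *possible* if some choice of the old layers $j,\dots,j+L-1$ would make the outcome a success. Fix a possible $j$, with corresponding $\gamma$, $\hat\gamma$ and $Q$. We claim that every possible $j'$ with $|j'-j|>L+M$ belongs to $Q$.

If not, $\gamma$ has an $(S,M)$-bypass of $[j',j'+L]$. The replaced subpath contains all visits of $\gamma$ to these levels, and it avoids $[j,j+L]$. It therefore lies in one of the two portions of $\gamma$ retained by $\hat\gamma$. Make the same replacement in $\hat\gamma$. By (a), we obtain two paths of time at most $\tau_n(\hat\omega)+\lambda$ with no common vertex in $[j',j'+L]$. This contradicts (b) at $j'$, and the claim follows.

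Thus at most $2(L+M)+1+4\xi R/\beta$ values of $j$ are possible. If the replacement layers were i.i.d., then $(\hat\omega,h)$ would be independent of $j-h$. The density bound therefore gives
$$\frac\beta8\le K\Big(\frac{2(L+M)+1}R+\frac{4\xi}\beta\Big).$$
This is false when $\xi$ is small and $R$ is large. $\Box$

## 5 Proof of Theorem 1

Perform an insertion ($+$) or a deletion ($-$) at $j$. An *$M$-repair* is an admissible path in the new configuration, obtained from the transported route by replacing at most one subpath with another. Both subpaths must stay within $M$ levels of $j$. Let $X_j^\pm(M)$ be the infimum of the times of the $M$-repairs, minus $\tau_n$. The new configuration is again i.i.d., so
$$g(n\pm1)-g(n)\le EX_h^\pm(M),\qquad X_h^\pm(M)\le Y_h^\pm.\tag{5.1}$$

**Lemma 3.** For every $M\ge4$, $\ \liminf_nEX_h^\pm(M)\ge\pm\mu$.

**Proof.** Let $U$ be a residue class modulo $3M$ in $[\sqrt n,n-\sqrt n]$, and perform the operation at every level of $U$. Repairs at these levels occupy disjoint slabs, so they can be made simultaneously. Therefore
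$$g(n\pm\#U)-g(n)\le\sum_{j\in U}EX_j^\pm(M).$$
The left side is $\pm\mu n/(3M)+o(n)$. Sum over the $3M$ classes. $\Box$

**Lemma 4.** Let $n\to\infty$ along a subsequence given by Proposition 5. For every $\epsilon>0$ there is $M\ge4$ such that, for large $n$, the variables $X_h^+(M)$ and $X_h^-(M)$ have a coupling in which their sum is nonpositive with probability at least $1-7\epsilon$.

**Proof.** By (2.6), choose $C_1>\limsup_nE(Y_h^++Y_h^-)$. Take $\delta$ and $\eta$ from Proposition 4 with $\theta=\epsilon^3/(15C_1)$. For large $L$ put
$$k=\Big\lfloor\frac{\epsilon\delta L}{4C_1}\Big\rfloor,\qquad K=e^{2\theta\delta L}+1,\qquad\text{so that}\quad\frac{\log K}k\le\epsilon^2.\tag{5.2}$$
The integers $L,S,R,m,n$ will be chosen large, in this order.

*Step 1: the crossing points take few values.* Let $\omega'$ be an i.i.d. configuration. Given $h$, choose independent levels $u_i$ uniformly in $h+2im+[0,m)$, for $1\le i\le k$. Write $U=(u_1,\dots,u_k)$ and $h^+=h+(2k+2)m$.

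Delete these $k$ layers from $\omega'$ to obtain $\omega$. Then $\omega$ is i.i.d. and independent of $(h,U)$. Let $\gamma$ be the route for $\tau_n(\omega)$, and transport it back to a path $\pi$ in $\omega'$. Write $T'$ for times in $\omega'$.

The difference $T'(\pi)-\tau_n(\omega)$ is a sum of $k$ variables of type $Y^+$. By transporting the route of $\omega'$ to $\omega$, we see that $\tau_n(\omega)-\tau_{n+k}(\omega')$ is at most a sum of $k$ variables of type $Y^-$. Markov's inequality gives
$$P\big(T'(\pi)>\tau_{n+k}(\omega')+\delta L/4\big)\le\epsilon+o(1).\tag{5.3}$$

For $m>L$, no deleted layer meets $[h,h+L]$ or $[h^+,h^++L]$. Apply Proposition 2 to the crossings of these two slabs by $\gamma$. Outside the event in (5.3) and an event of vanishing probability, the first vertices of $\pi$ on the two faces of each slab satisfy (3.5) for $\tau_{n+k}(\omega')$. Then the first vertices $y$ and $y^+$ of $\pi$ on the levels $h$ and $h^+$ lie in $N_h(\omega')$ and $N_{h^+}(\omega')$, respectively.

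Set $Z=(y,y^+)$ if these two memberships hold and both sets have at most $e^{\theta\delta L}$ elements. Otherwise set $Z=*$. By Proposition 4, we can fix $L$ so that
$$P(Z=*)\le2\epsilon\tag{5.4}$$
for every $m>L$ and all large $n$. Given $(\omega',h)$, the variable $Z$ is a function of $U$ with at most $K$ values.

*Step 2: two deletions with the same crossing points.* Conditionally on $(\omega',h,Z)$, take independent copies $U^1,U^2$ of $U$. For $a=1,2$, write $\omega^a,T^a,\gamma^a,\pi^a$ for the associated objects. We keep $P$ for this law. Let $P_0$ be the law under which $U^1$ and $U^2$ are independent given only $(\omega',h)$.

Let $\rho(z)=P(Z=z\mid\omega',h)$. The density of $P$ with respect to $P_0$ is $1_{\{Z(U^1)=Z(U^2)\}}/\rho(Z(U^1))$. Since $P(\rho(Z)<\epsilon/K)\le\epsilon$, every event $B$ satisfies
$$P(B)\le\epsilon+(K/\epsilon)P_0(B).\tag{5.5}$$

The $u_i$ are independent given $(\omega',h)$. By the chain rule for mutual information,
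$$\sum_{i=1}^kI(u_i;Z\mid\omega',h)\le I(U;Z\mid\omega',h)\le\log K.$$
By (5.2), some index $i$ has a term at most $\epsilon^2$. Fix this index and put $u=u_i^2$. Given $(\omega',h,Z)$, the level $u$ is independent of $U^1$. Pinsker's inequality therefore gives
$$\big\|\operatorname{Law}_P(\omega',h,U^1,u)-\operatorname{Law}_{P_0}(\omega',h,U^1,u)\big\|_{TV}\le\epsilon.\tag{5.6}$$

*Step 3: the two paths meet on both sides of $u$.* Consider the following conditions, with all levels numbered as in $\omega'$.

(i) The $2k$ levels of $U^1$ and $U^2$ are more than $4R$ apart.

(ii) For $a=1,2$, take the variables $Y^+$ of $\gamma^a$ for reinserting the layers $U^a$, and its variables $Y^-$ at the levels $U^{3-a}$. Their sum is at most $S/2$.

(iii) $D_j(\pi^a)<R$ for $a=1,2$ and $j\in\{h,\,u-2R,\,u,\,u+2R\}$.

(iv) In $\omega^1$, neither $[u-2R,u-R]$ nor $[u+R,u+2R]$ is $(S,\,h^+-h+R)$-bypassed.

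Under $P_0$, each $\omega^a$ is independent of $(h,U^1,U^2)$, so the estimates of Sections 2 and 4 apply at these levels. Condition (ii) has probability close to one for large $S$, by (2.6). Conditions (iii) and (iv) then have probability close to one for large $R$, by Propositions 2 and 5. These choices of $S$ and $R$ do not depend on $m$. Finally, (i) has probability close to one for large $m$, and we also require $m>4R$.

We can thus make the total $P_0$-probability of failure at most $\epsilon^2/K$. By (5.4) and (5.5), with $P$-probability at least $1-4\epsilon$, conditions (i)–(iv) hold and $Z\ne*$. We work on this event.

Both paths pass through $y$ and $y^+$, and each $\gamma^a[y,y^+]$ is optimal in its own configuration. Transporting $\pi^1[y,y^+]$ to $\omega^2$ and using (ii), we get
$$T^2(\gamma^2[y,y^+])\le T^1(\gamma^1[y,y^+])+S/2.$$
Now transport $\pi^2[y,y^+]$ to $\omega^1$, and substitute it for $\gamma^1[y,y^+]$. By (ii) again, the resulting path has time at most $\tau_n(\omega^1)+S$.

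By (iii), both subpaths stay in the levels $[h-R,h^+]$, and the rest of $\gamma^1$ avoids $[u-2R,u+2R]$. Condition (iv) therefore provides common vertices $z,z'$ of $\pi^1$ and $\pi^2$ with
$$z_1\in[u-2R,u-R],\qquad z_1'\in[u+R,u+2R].$$
By (iii), each $\pi^a$ visits $z$ before $z'$. Also, $\pi^a[z,z']$ contains every visit of $\pi^a$ to level $u$, and it stays within $3R$ levels of $u$.

*Step 4: the two repairs cancel.* Put $M=4R$. By (i), near level $u$ the configuration $\omega^1$ is a translate of $\omega'$, while $\omega^2$ is a translate of $\omega'$ with layer $u$ deleted. Define
$$\Delta=T^1(\gamma^1[z,z'])-T^2(\gamma^2[z,z']).$$
If we reinsert layer $u$ in $\omega^2$, then substituting $\gamma^1[z,z']$ into $\gamma^2$ gives an $M$-repair of cost $\Delta$. If we delete layer $u$ from $\omega^1$, then substituting $\gamma^2[z,z']$ into $\gamma^1$ gives an $M$-repair of cost $-\Delta$. So the two optimal repair costs have a nonpositive sum.

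The first cost depends only on the second copy. Its law is within $o(1)$ of the law of $X_h^+(M)$ in total variation. The second cost is a function of $(\omega',h,U^1,u)$; define it to be zero if $u$ is one of the levels of $U^1$. By (5.6), its law is within $\epsilon+1/m+o(1)$ of the law of $X_h^-(M)$. Correcting the two marginals by maximal couplings proves the lemma. $\Box$

**Proof of Theorem 1.** Given any sequence $n\to\infty$, pass to a subsequence as in Proposition 5. Fix $\zeta>0$. By (2.6) and (5.1), the positive parts of $X_h^\pm(M)$ are asymptotically uniformly integrable, uniformly in $M$. Hence Lemma 4, with $\epsilon$ small enough, gives an $M$ such that
$$\limsup_n\big(EX_h^+(M)+EX_h^-(M)\big)\le\zeta.$$
Combining this with (5.1) and Lemma 3,
$$\limsup_n\big(g(n+1)-g(n)\big)\le\mu+\zeta,\qquad \limsup_n\big(g(n-1)-g(n)\big)\le-\mu+\zeta.$$
Since $\zeta$ and the original sequence were arbitrary, both bounds hold along the full sequence with $\zeta=0$. The first says that the upper limit of the increments is at most $\mu$, and the second says that their lower limit is at least $\mu$. Therefore $g(n+1)-g(n)\to\mu>0$. $\Box$
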